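\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\NT}{\mathcal{NT}}
\newcommand{\NO}{\mathcal{NO}}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
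\newcommand{\nd}{\dim_{\mathrm{nuc}}}
\newcommand{\ca}{\mathrm{C}^*}
\newcommand{\her}{\operatorname{her}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\QT}{\operatorname{QT}}
\newcommand{\ol}{\overline}
\newcommand{\un}{\underline}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Nuclear dimension of Nica-Pimsner algebras]{Nuclear dimension of Nica-Pimsner algebras and of crossed products by the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finite nuclear dimension passes from a separable C*-algebra $A$ to its crossed product by an arbitrary automorphism, with $\nd(A\rtimes\bZ)+1\le 200(\nd A+1)^2$. There is no hypothesis of simplicity, commutativity, freeness or Rokhlin type. It follows that finite nuclear dimension passes from the unit fibre of a Fell bundle over a polycyclic group to its C*-algebra. It also passes from the coefficient algebra of a compactly aligned product system over $\bZ_+^d$ to every quotient of its Toeplitz-Nica-Pimsner algebra. Thus the simple non-elementary quotients are $\Z$-stable, and they are classifiable when they satisfy the UCT.

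The main tool is a countable sum theorem for nuclear dimension. It merges arbitrarily many partial approximations while only doubling the number of colours.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Product systems}

A product system $X$ over $\bZ_+^d$ is a family of C*-correspondences over a C*-algebra $A$ that multiply according to the semigroup law. The quotients of its Toeplitz-Nica-Pimsner algebra $\NT_X$ include the Cuntz-Nica-Pimsner algebra $\NO_X$. Through these one obtains crossed products by commuting automorphisms or endomorphisms, and the algebras of topological higher-rank graphs.

Dessi and Kakariadis \cite{DK23} have determined all gauge-invariant quotients of $\NT_X$ when $X$ is strong compactly aligned. They present this as a step in a programme that aims to bring these algebras within the Elliott classification. The regularity hypothesis of the classification theorem is finite nuclear dimension \cite{WZ10}. The question behind the programme is therefore whether finite nuclear dimension passes from $A$ to $\NT_X$.

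\subsection{Motivation}

This question is already difficult for one automorphism, and the known answers are of three kinds.

The first kind assumes a Rokhlin property. Hirshberg, Winter and Zacharias \cite{HWZ15} treated automorphisms of finite Rokhlin dimension. Brown, Tikuisis and Zelenberg \cite{BTZ18} extended their result to finitely generated projective correspondences of finite Rokhlin dimension, and this is the model for the programme of \cite{DK23}.

The second kind uses commutativity. After work of Toms and Winter \cite{TW13} and of Szab\'o \cite{Sza15} on free actions, Hirshberg and Wu \cite{HW17} bounded $\nd(C_0(Y)\rtimes\bZ)$ for every homeomorphism of a finite dimensional space. See \cite{HW23} for virtually nilpotent groups, and \cite{EW24} for group C*-algebras of virtually polycyclic groups.

The third kind assumes simplicity. Actions of amenable groups on simple, unital, nuclear, stably finite, $\Z$-stable algebras were recently shown to be equivariantly $\Z$-stable \cite{OAIeq}, and Gardella \cite{Gar26} extended this to amenable actions.

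None of these covers a general automorphism of a non-simple, noncommutative algebra. The gap matters for product systems, whose fixed point algebras have many ideals even when $A$ is simple.

\subsection{Summary of main results}

We answer the question affirmatively, in every rank and for every compactly aligned product system. The essential case is that of a single automorphism, for which we know of no earlier proof even when $A$ is AF. The bounds are explicit, but we have not tried to optimise them.

\subsection{Description of main results}

All algebras in the following statements are separable.

\medskip
\noindent{\bf Theorem A.} \emph{(Theorem \ref{T:main}) For every automorphism $\al$ of a C*-algebra $A$ we have}
\[
\nd(A\rtimes_\al\bZ)+1\le 200\,(\nd A+1)^2 .
\]

\noindent{\bf Theorem B.} \emph{(Theorem \ref{T:fell}) Let $\{B_g\}_{g\in G}$ be a Fell bundle over a polycyclic group. If $B_e$ has finite nuclear dimension, then so does the C*-algebra of the bundle.}

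\medskip
\noindent{\bf Theorem C.} \emph{(Theorem \ref{T:NT}) Let $X$ be a compactly aligned product system over $\bZ_+^d$ with coefficients in $A$. Then}
\[
\nd\NT_X+1\le\big(1600\,(\nd A+1)\big)^{2^d},
\]
\emph{and the same bound holds for every quotient of $\NT_X$. If the left actions are by compacts, then $\NT_X$ has finite nuclear dimension if and only if $A$ does.}

\medskip
\noindent{\bf Corollary D.} \emph{(Corollary \ref{C:class}) Suppose in addition that $\nd A<\infty$. Then every simple non-elementary quotient of $\NT_X$ is $\Z$-stable. If the ideals of $A$ satisfy the UCT, then every such quotient by a gauge-invariant ideal is classifiable.}

\medskip

The usual estimate for an extension adds the colours of the ideal to those of the quotient. Theorem A needs unboundedly many partial approximations, so we must avoid this addition. We let each colour be a one-dimensional subhomogeneous algebra, called a tree. By Lin's theorem on almost commuting matrices, a finer approximation can be grafted onto a tree, and the result is again a tree. This gives the sum theorem (Theorem \ref{T:sum}).

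We then split $A$ according to multiplicity. Where multiplicities are one, the relevant spectrum has finite dimension. We treat short and long orbits separately, as in \cite{HW17}, with markers in the spirit of \cite{Sza15}. The sum theorem removes these regions at many successive scales. On what remains, the corner maps of Robert and Tikuisis \cite{RT17} give many commuting noncommutative systems. Their tensor product contains an almost invariant copy of $\Z$ (Theorem \ref{T:tensor}). The proof of that fact uses a central limit theorem for commuting orbits together with the Powers-St\o rmer inequality. This idea appears for traces in \cite{OAIeq}, whereas here we need quasitraces and norm estimates.

We rely on two results from recent preprints \cite{OAIdim,OAIch}, both stated in Theorem \ref{T:quoted}. The sum theorem also bounds the nuclear dimension of iterated extensions (Corollary \ref{C:ext}). Extensions are the subject of the recent preprint \cite{EFS26}, and we claim no priority for that corollary.

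\subsection{Contents of sections}

Section \ref{S:pre} fixes notation and lists the quoted results. Section \ref{S:sum} proves the sum theorem, and Section \ref{S:tensor} deals with tensor powers. These two sections are independent. Section \ref{S:cross} proves Theorem A, and Section \ref{S:app} contains the applications.

\section{Preliminaries}\label{S:pre}

\subsection{Notation}

We write $C^1_+$ for the positive contractions of a C*-algebra $C$, and $\her(a)=\ol{aCa}$. For $a,b\in C^1_+$ we write $a\ll b$ if $ba=a$. The ideal generated by the commutators is denoted by $[C,C]$. It has no characters, and it contains every $x$ with $x^2=0$. We put $[N]=\{1,\dots,N\}$.

Order zero maps are completely positive and contractive (c.p.c.). By \cite{WZ09} they correspond to $*$-homomorphisms of the cone $C_0(0,1]\otimes C$. They have the form $\phi=w\pi_\phi$, where $\pi_\phi$ is a $*$-homomorphism into the bidual commuting with the positive contraction $w$, and we write $f(\phi)=f(w)\pi_\phi$. Order zero maps with finite dimensional domain, and hence square-zero elements, lift along quotient maps.

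Fix a free ultrafilter $\om$ on $\bN$. We write $C_\om$ for the ultrapower and $\prod_\om C_n$ for ultraproducts. We often use Kirchberg's \emph{$\eps$-test} \cite{Kir06}. Suppose that $f_{k,n}\colon X_n\to[0,\infty)$ are functions, and that for all $k_0$ and $\eps>0$ some sequence $(x_n)_n$ has $\lim_\om f_{k,n}(x_n)<\eps$ for $k\le k_0$. Then there is a sequence for which all these limits vanish.

\subsection{Quoted results}

Nuclear dimension does not increase under passage to hereditary subalgebras, quotients, inductive limits, unitisations or Morita equivalent separable algebras. Moreover $\nd C_0(Y)=\dim Y$ for second countable $Y$; see \cite{WZ10}. Tensor powers are always maximal.

\begin{theorem}\label{T:quoted}
Let $C$ be a separable C*-algebra.
\begin{enumerate}[\upshape(i)]
\item \cite[Theorem 1.3]{OAIdim} If $C$ is nuclear, then $\nd(C\otimes\Z)\le1$.
\item \cite[Theorem 1.2]{OAIch} If $C$ is unital and has no characters, then some $C^{\otimes k}$ receives a unital $*$-homomorphism from the dimension drop algebra $I_{2,3}$. Hence $C^{\otimes\infty}$ contains $\Z$ unitally, by \cite[Theorem 1.1]{DT09}.
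\item \cite[Theorem 4.1]{HWZ15} If $C$ is unital and an automorphism of $C$ has Rokhlin dimension zero, then $\nd(C\rtimes\bZ)+1\le4(\nd C+1)$.
\item \cite{Lin97} Two commuting selfadjoint elements of an ultraproduct of finite dimensional C*-algebras lift to commuting selfadjoint sequences.
\item \cite{ELP98,Win04} One-dimensional noncommutative CW complexes are semiprojective and have nuclear dimension at most one.
\end{enumerate}
\end{theorem}

\section{A sum theorem for nuclear dimension}\label{S:sum}

In this section $B$ is a separable unital C*-algebra, $F$ denotes a finite subset of $B$, and $\eps>0$.

\subsection{Coloured elements}

\begin{definition}
An element $z\in B^1_+$ is \emph{$(F,\eps)$-elementary} if there is an order zero map $\phi\colon E\to B$, with $E$ finite dimensional, such that
\[
\|zb-bz\|<\eps\quad\text{and}\quad\dist(zb,\phi(E))<\eps\quad\text{for all }b\in F\cup\{1\}.
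\]
An element of $B^1_+$ \emph{has $d$ colours at $(F,\eps)$} if it is within $\eps$ of a sum of $d$ such elements. We write $\G_d$ for the set of $(z_n)_n\in(B_\om)^1_+$ such that, for every $(F,\eps)$, $\om$-almost all $z_n$ have $d$ colours at $(F,\eps)$.
\end{definition}

The set $\G_d$ commutes with $B$ and is closed under multiplication by scalars in $[0,1]$. A contraction in $\G_d+\G_{d'}$ lies in $\G_{d+d'}$. Membership of $\G_d$ amounts to countably many tests, so it can be included in the $\eps$-test. By the same test, every element of $\G_d$ is a sum of $d$ elements of $\G_1$.

\begin{lemma}\label{L:struct}
Let $z\in\G_1$. There are finite dimensional algebras $E_n$, isometric order zero maps $\phi_n\colon E_n\to B$ and c.p.c.\ maps $\psi_n\colon B\to E_n$ with the following properties. The induced map $\psi\colon B\to\E:=\prod_\om E_n$ has order zero, and $\phi\psi(b)=zb$. With $p=\psi(1)$,
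\begin{equation}\label{eq:absorb}
b\,\phi(py)=\phi(\psi(b)y),\qquad \phi(yp)\,b=\phi(y\psi(b))\qquad(b\in B,\ y\in\E).
\end{equation}
In particular, if $1\in\G_d$ then $\nd B<d$.
\end{lemma}

\begin{proof}
The $\eps$-test gives $\phi_n$ with $\lim_\om\dist(z_nb,\phi_n(E_n))=0$ for all $b$. After deleting and rescaling summands of $E_n$, both $\phi_n$ and $\phi_n^2$ are isometric. Evaluation at the endpoint of the cone is then a $*$-homomorphism $\ca(\phi_n(E_n))\to E_n$ that inverts $\phi_n$. Extend it to a c.p.c.\ map $P_n\colon B\to E_n$ by Arveson's theorem, and put $\psi_n(b)=P_n(z_n^{1/2}bz_n^{1/2})$. Then $\phi\psi(b)=zb$.

If $bb'=0$, then $\phi^2(\psi(b)\psi(b'))=z^2bb'=0$. Thus $\psi$ has order zero. Finally $b\phi(p)=\phi(\psi(b))=\phi(p)b$, and multiplying the $n$-th coordinate by $\pi_{\phi_n}(y_n)$ gives \eqref{eq:absorb}.
\end{proof}

\begin{lemma}\label{L:crit}
Let $C$ be separable with $\nd C<d$, let $\Phi\colon C\to B_\om$ be an order zero map, and let $z=\Phi(c)$ with $c\in C^1_+$. Suppose that $\|zb-bz\|<\eps$ and $\dist(zb,\Phi(C))<\eps$ for all $b\in F$. Then $\om$-almost all $z_n$ have $d$ colours at $(F,3\eps)$. If $\Phi$ takes values in $B$, then the same holds for $z$.
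\end{lemma}

\begin{proof}
A sequence of $d$-coloured approximations of $C$ writes the inclusion $C\to C_\om$ as a sum of $d$ c.p.\ maps. By Arveson's Radon-Nikodym theorem, each summand is multiplication by a positive operator that commutes with $C$. Evaluate the summands at a late element of an approximate unit. This gives $h_1,\dots,h_d\in C^1_+$ and order zero maps $\phi_j\colon E_j\to C$, with $E_j$ finite dimensional, such that the numbers
\[
\|h_jx-xh_j\|,\qquad\dist(h_jx,\phi_j(E_j)),\qquad\Big\|x-\sum_jh_jx\Big\|
\]
are as small as we wish for $x$ in a given finite set.

Choose $c_b\in C$ with $\|zb-\Phi(c_b)\|<\eps$, and apply this to $c$ and the $c_b$. Put $z_j=\Phi(h_j^{1/2}ch_j^{1/2})$. Up to arbitrarily small errors we have $z=\sum_jz_j$ and $z_j=\pi_\Phi(h_j)z=z\pi_\Phi(h_j)$. Hence $z_jb$ is within $\eps$ of $\Phi(h_jc_b)$, and $bz_j$ is within $2\eps$ of $\Phi(c_bh_j)$. It remains to lift the order zero maps $\Phi\phi_j$.
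\end{proof}

In particular $\nd B<d$ implies $1\in\G_d$.

\begin{lemma}\label{L:subq}
Let $I\subseteq J$ be ideals of $B$ with $\nd(J/I)<d$. Then there is $z\in\G_d$ with $(1-z)J\subseteq I_\om$. If a unital subalgebra $A\subseteq B$ contains approximate units of $I$ and $J$, then we may take $z\in A_\om$.
\end{lemma}

\begin{proof}
Let $f\in I_\om\cap B'$ be given by a quasicentral approximate unit of $I$. Then $x+I\mapsto(1-f)x$ is an order zero map $J/I\to B_\om$. Apply Lemma \ref{L:crit} to $(1-f)e$, where $e$ runs through a quasicentral approximate unit of $J$, and use the $\eps$-test. Quasicentral approximate units exist in the convex hull of any approximate unit, which gives the last claim.
\end{proof}

\subsection{Trees}

\begin{definition}
The class of \emph{trees} is the smallest class of C*-algebras that contains $\bC$ and has the following property. If $T'$ is a tree, $E$ is finite dimensional and $\theta\colon T'\to E$ is a unital $*$-homomorphism, then
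\[
\operatorname{Cyl}(\theta)=\{(t,f)\in T'\oplus C([0,1],E)\mid f(0)=\theta(t)\}
\]
is a tree. A \emph{tree in $B$} is the image of a tree under a unital $*$-homomorphism.
\end{definition}

Trees are one-dimensional noncommutative CW complexes. Indeed, $\theta$ is a sum of finitely many irreducible representations, so it factors through the vertices of $T'$ after a subdivision of the edges. Thus Theorem \ref{T:quoted}(v) applies to them.

\begin{lemma}\label{L:split}
Let $T$ be a tree, let $\E$ be an ultraproduct of finite dimensional algebras, and let $\psi\colon T\to\E$ be an order zero map with $p=\psi(1)$. For every $\eta>0$ there is a projection $q\in\E\cap\psi(T)'$ such that $qp\ge\eta q$ and $\|(1-q)p\|\le\eta$.
\end{lemma}

\begin{proof}
For $T=\bC$ take spectral projections of a lift of $p$. Let $T=\operatorname{Cyl}(\theta\colon T'\to E)$, and assume the claim for $T'$. The ideal $C_0(0,1]\otimes E$ of $T$ gives an order zero map $\chi(e)=\psi(\id\otimes e)$ on $E$. The element $h=\chi(1)$ commutes with $\psi(T)$, and
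\[
\psi(T)h\subseteq\ca(p,\chi(E)),
\]
by the Stone-Weierstrass theorem applied to the cone over the ideal.

Fix $\de>0$ and matrix units $e^i_{st}$ for the summands of $E$, and put $h_i=\chi(e^i_{11})$. By Theorem \ref{T:quoted}(iv), the pair $(h_i,p)$ has commuting lifts. Their spectral projections give commuting projections $r_i,q_i\in\E$ that commute with $h_i$ and $p$, such that
\[
r_ih_i\ge\de r_i,\quad\|(1-r_i)h_i\|\le\de,\quad q_ip\ge\eta q_i,\quad\|(1-q_i)p\|\le\eta .
\]
The elements $v_{i,s}=\chi(e^i_{s1})r_ih_i^{-1}$ are partial isometries with source $r_i$ and orthogonal ranges, and they commute with $p$. Put
\[
r=\sum_{i,s}v_{i,s}v_{i,s}^*,\qquad q'=\sum_{i,s}v_{i,s}q_iv_{i,s}^* .
\]
These projections commute with $p$ and $\chi(E)$, and hence with $\psi(T)h$. Since $h$ is invertible on them, they commute with $\psi(T)$. Moreover $\|(1-r)h\|\le\de$, $q'p\ge\eta q'$ and $\|(r-q')p\|\le\eta$.

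Embed $T'$ in $T$ by $t\mapsto(t,\theta(t))$, with constant second coordinate. The corner $(1-r)\E(1-r)$ is an ultraproduct of finite dimensional algebras. The inductive hypothesis for $(1-r)\psi|_{T'}$ gives a projection $q''\le1-r$. Then $q=q'+q''$ commutes with $p$ and satisfies both inequalities.

If $f$ is $L$-Lipschitz, then $x=(0,f-f(0))$ satisfies $\psi(x)^*\psi(x)\le L^2h^2$, so $\|(1-r)\psi(x)\|\le L\de$. Hence $q$ commutes with $\psi(t,f)$ up to $2L\de$. Such elements $(t,f)$ are dense in $T$, so the $\eps$-test finishes the proof.
\end{proof}

\begin{proposition}\label{P:graft}
Let $C$ be a tree in $B$ and let $z\in\G_1$. Then there are trees $C_n$ in $B$ such that $C\cup zB\subseteq\prod_\om C_n$.
\end{proposition}

\begin{proof}
Write $C=\iota(T)$ for a tree $T$, take $\phi,\psi,p$ from Lemma \ref{L:struct}, and fix $0<\eta<1$. By the $\eps$-test, it suffices to find $C_n$ whose ultraproduct contains $C$ and is within $3\eta\|b\|$ of each $zb$.

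Apply Lemma \ref{L:split} to $\psi\iota$ to obtain $q$. Then $\|\psi(b)-q\psi(b)q\|\le2\eta\|b\|$ for $b\in B$. Put $\theta(t)=p^{-1}q\,\psi\iota(t)$. By \eqref{eq:absorb},
\begin{equation}\label{eq:norm}
\iota(t)\phi(y)=\phi(\theta(t)y),\qquad\phi(y)\iota(t)=\phi(y\theta(t))\qquad(t\in T,\ y\in q\E q).
\end{equation}
Lift $q$ to projections $q_n$, and replace $E_n$ by $q_nE_nq_n$. Put $w_n=\phi_n(1)$ and $\phi_n'=(\phi_n-\eta)_+$. Let $N_n$ be the set of $b\in B$ for which there is $\kappa_n(b)\in E_n$ with
\[
b\,\phi_n'(y)=\phi_n'(\kappa_n(b)y),\qquad\phi_n'(y)\,b=\phi_n'(y\kappa_n(b))\qquad(y\in E_n).
\]
Since $\phi_n'$ is injective, $N_n$ is a unital C*-subalgebra and $\kappa_n$ is a unital $*$-homomorphism.

Choose $g\in C_0(0,1]^1_+$ with $g=1$ on $[\eta,1]$. By \eqref{eq:norm}, $\iota(t)$ is represented by the sequence
\[
g(\phi_n)(\theta(t)_n)+(1-g(w_n))^{1/2}\iota(t)(1-g(w_n))^{1/2}\in N_n .
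\]
Hence $\iota$ maps $T$ into $\prod_\om N_n$. By semiprojectivity it lifts to unital $*$-homomorphisms $\iota_n\colon T\to N_n$, for $\om$-almost all $n$. Let $\hat\phi_n'$ be the $*$-homomorphism of the cone associated with $\phi_n'$. Then
\[
(t,f)\longmapsto\iota_n(t)+\hat\phi_n'(f-f(0))
\]
is a unital $*$-homomorphism $\operatorname{Cyl}(\kappa_n\iota_n)\to B$. Its image $C_n$ contains $\iota_n(T)$ and $\phi_n'(E_n)$, as required.
\end{proof}

\subsection{The sum theorem}

\begin{theorem}\label{T:sum}
Let $z^{(1)},z^{(2)},\ldots\in\G_d$ be represented by sequences in $B^1_+$, and fix $(F,\eps)$. We can choose indices $n_1,n_2,\dots$ successively, each being arbitrary in a member of $\om$ determined by the earlier choices, so that the following holds. Put
\[
y_k=z^{(k)}_{n_k},\qquad s_k=(1-y_1)^{1/2}\cdots(1-y_k)^{1/2},\qquad r_k=s_ks_k^* .
\]
Then for every $k$ the element $1-r_k$ has $2d$ colours at $(F,\eps)$. Moreover $r_{k+1}\le r_k\le1-y_k+\eps$.
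\end{theorem}

\begin{proof}
Assume that $1\in F$ and that $F$ consists of contractions. Write $z^{(k)}=\sum_{j=1}^dz^{(k,j)}$ with $z^{(k,j)}\in\G_1$. Lift the summands to positive sequences that add up to the given lift, and let $y_{k,j}$ be their terms of index $n_k$. With $s_0=r_0=1$, put
\[
x_{k,j}=\sum_{l\le k}s_{l-1}y_{l,j}s_{l-1}^*,\qquad\text{so that}\qquad\sum_jx_{k,j}=1-r_k .
\]

Fix $\de>0$. Starting from $C_{0,j}=\bC1$, we choose $n_k$ and trees $C_{k,j}$ in $B$ such that, for $b\in F$,
\begin{enumerate}[(a)]
\item $\|[y_{k,j},b]\|+2\|[(1-y_k)^{1/2},b]\|<2^{-k}\de$;
\item $\dist(x_{k,j}b,C_{k,j})<(1-2^{-k-1})\de$;
\item $r_k\le1-y_k+\eps$.
\end{enumerate}
Conditions (a) and (c) hold for $\om$-almost all $n_k$, because the $z^{(k,j)}$ commute with $B$. For (b), note that
\[
x_{k,j}b=x_{k-1,j}b+s_{k-1}y_{k,j}s_{k-1}^*b .
\]
As $n_k\to\om$, the second term represents $z^{(k,j)}r_{k-1}b$. So Proposition \ref{P:graft}, applied to $C_{k-1,j}$ and $z^{(k,j)}$, gives (b) for $\om$-almost all $n_k$.

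Fix $k$ and $j$. Define $w_k=0$ and $w_{l-1}=y_{l,j}+(1-y_l)^{1/2}w_l(1-y_l)^{1/2}$ for $l\le k$. These are positive contractions, and $w_0=x_{k,j}$. By (a), we have $\|[w_{l-1},b]\|\le\|[w_l,b]\|+2^{-l}\de$. Hence $\|[x_{k,j},b]\|<\de$.

By (b), $x_{k,j}$ is within $2\de$ of a positive contraction in $C_{k,j}$. Since $\nd C_{k,j}\le1$, Lemma \ref{L:crit} shows that this contraction has two colours at $(F,15\de)$. Summing over $j$ proves the claim, provided that $\de$ is small in terms of $\eps$ and $d$.
\end{proof}

\begin{corollary}\label{C:ext}
Let $0=I_0\subseteq\dots\subseteq I_N=C$ be ideals of a separable C*-algebra with $\nd(I_k/I_{k-1})\le m$ for all $k$. Then $\nd C\le2m+1$.
\end{corollary}

\begin{proof}
After unitising, we may assume that $C=B$ is unital. Let $z^{(k)}\in\G_{m+1}$ be given by Lemma \ref{L:subq} for $I_{N-k}\subseteq I_{N-k+1}$. In Theorem \ref{T:sum}, choose the indices so that, inductively, $\dist(r_k,I_{N-k})<k\eps/N$. Then $\|r_N\|<\eps$. As $(F,\eps)$ is arbitrary, we obtain $1\in\G_{2m+2}$.
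\end{proof}

\section{Tensor powers of an automorphism}\label{S:tensor}

Let $P$ be a separable unital C*-algebra without characters, equipped with an automorphism. Put $\Q=(P^{\otimes\infty})_\om$, and let $\al$ be the induced automorphism. Our aim is to find a unital copy of $\Z$ in the fixed point algebra $\Q^\al$.

\subsection{Quasitraces and fluctuations}

Splitting $\bN$ into infinitely many infinite sets gives equivariant unital endomorphisms $x\mapsto x^{(k)}$ of $\Q$ with pairwise commuting ranges. We call $k$ a \emph{site}, we relabel sites freely, and we write $x^I=\prod_{k\in I}x^{(k)}$. A product of full elements on distinct sites is full. By Theorem \ref{T:quoted}(ii), we may fix a unital copy of $\Z$ in $\Q$, and every separable subset of $\Q$ commutes with some such copy.

Let $\QT$ be the set of normalised $2$-quasitraces on $\Q$. It may be empty, and suprema over the empty set are zero. The letter $\tau$ ranges over $\QT$, and $\sigma$ ranges over the tracial states. We use the following facts from \cite{BH82} and \cite[Section 3]{Haa14}. Each $\tau$ is monotone, is linear on commutative subalgebras, and has an associated dimension function $d_\tau$. With $\|x\|_\tau=\tau(x^*x)^{1/2}$, we have $\|axb\|_\tau\le\|a\|\|x\|_\tau\|b\|$ and
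\begin{equation}\label{eq:quasi}
\|x+y\|_\tau^{2/3}\le\|x\|_\tau^{2/3}+\|y\|_\tau^{2/3},\qquad\tau(a+b)^{1/2}\le\tau(a)^{1/2}+\tau(b)^{1/2}\quad(a,b\ge0).
\end{equation}
On a unital copy of $\Z$, each $\tau$ is the unique trace $\tr$, whose dimension function we denote by $d$.

Call a bounded sequence $(x_i)_i$ \emph{negligible} if $\sup_\tau\|x_i\|_\tau\to0$. These sequences form a closed ideal. By \eqref{eq:quasi}, if two bounded selfadjoint sequences differ by a negligible one, then $\tau(g(x_i))-\tau(g(x_i'))\to0$ uniformly in $\tau$, for every continuous $g$.

If $w\ge0$ commutes with the site $k$, then $x\mapsto\tau(x^{(k)}w)$ is $\tau(w)$ times an element of $\QT$. Thus, for selfadjoint $y,y'$ and selfadjoint $w$ commuting with that site,
\begin{equation}\label{eq:cond}
\tau(y)=\tau(y')\text{ for all }\tau\quad\Longrightarrow\quad\tau(y^{(k)}w)=\tau(y'^{(k)}w)\text{ for all }\tau .
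\end{equation}

\begin{lemma}\label{L:comp}
Let $s$ and $a\ll a'$ be in $\Q^1_+$, with $a$ full. If $n\,d_\tau(s)<k\,d_\tau(a)$ for all $\tau$, then there is $x\in M_{k,n}(\Q)$ with $x^*x=s\otimes1_n$ and $(a'\otimes1_k)x=x$.
\end{lemma}

\begin{proof}
Every separable subset of $\Q$ lies in a $\Z$-stable subalgebra. Hence the Cuntz semigroup $W(\Q)$ is almost unperforated \cite[Theorem 4.5]{Ror04}. As $a$ is full, \cite[Proposition 3.2]{Ror04} and \cite{BH82} give $s\otimes1_n\precsim a\otimes1_k$. This proves the claim for each $(s-\eps)_+$, and the $\eps$-test proves it for $s$.
\end{proof}

Put $\mu_N(y)=\frac1N\sum_{k\le N}y^{(k)}$ and $S_N(y)=N^{1/2}\mu_N(y)$. For selfadjoint $y$, put
\[
\|y\|_T=\sup_\sigma\sigma(y^2)^{1/2},\qquad\tn{y}=\limsup_N\sup_\tau\|S_N(y)\|_\tau .
\]
We call $y$ \emph{centred} if $\tau(y)=0$ for all $\tau$.

\begin{lemma}\label{L:fluct}
Let $y,y'\in\Q$ be selfadjoint.
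\begin{enumerate}[\upshape(i)]
\item If $\sigma(y)\in[s,t]$ for all $\sigma$, then $(f(\mu_N(y)))_N$ is negligible for every continuous $f$ that vanishes on $[s,t]$.
\item If $\tau(y)=\tau(y')$ and $\tau(y^2)=\tau(y'^2)$ for all $\tau$, then $\tn{y-y'}\le7\|y\|_T$.
\item If $y$ is centred, then $\tn{y}\le\|y\|_T$. Moreover, uniformly in $\tau$,
\[
\tau(S_N(y)^j)=\gamma_j\,\tau(\mu_N(y^2)^{j/2})+O(N^{-1/2}),
\]
where $\gamma_j$ is the $j$-th standard Gaussian moment.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y,y'$ be as in (ii), fix $\tau$, and write $y_I=\sum_{k\in I}y^{(k)}$. Averaging over the subsets $I\subseteq[N]$ gives one with $\|y_I-y_{I^c}\|_\tau^2\le N\tau(\mu_N(y^2))$. The three elements
\[
a_1=y_I-y_{I^c},\qquad a_2=y_I-y'_{I^c},\qquad a_3=y'_I-y'_{I^c}
\]
are each a sum of commuting terms. Expanding the squares and using \eqref{eq:cond} shows that the $\|a_i\|_\tau$ are equal. Since $(y-y')_{[N]}=2a_2-a_1-a_3$, we obtain from \eqref{eq:quasi} that
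\begin{equation}\label{eq:sym}
\|S_N(y-y')\|_\tau^2\le49\,\tau(\mu_N(y^2)).
\end{equation}

Modulo negligible sequences, $\mu=(\mu_N)_N$ is a unital positive map. Its range is commutative, because commutators of averages have norm $O(1/N)$. By \eqref{eq:sym} it satisfies $\mu(x^*x)=\mu(xx^*)$. Composing $\mu$ with any character of the algebra generated by its range therefore gives a tracial state. This proves (i), and then \eqref{eq:sym} gives (ii).

For (iii), expand $S_N(y)^j$ in the commutative algebra generated by the $y^{(k)}$. By \eqref{eq:cond}, a term in which some site occurs exactly once has quasitrace zero. Among the other terms, those that are not pairings number $O(N^{(j-1)/2})$. The pairings give the stated formula, which is exact for $j=2$. Now (i) gives $\tn{y}\le\|y\|_T$.
\end{proof}

\subsection{Invariant random variables}

A selfadjoint contraction $h\in\Q^\al$ is \emph{uniform} if its distribution under every $\tau$ is normalised Lebesgue measure $\lambda$ on $[-1,1]$, and $g(h)$ is full whenever $g\ge0$ is non-zero at $1$ or at $-1$.

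\begin{proposition}\label{P:gauss}
Suppose that for every $\eps>0$ there are selfadjoint $y,k\in\Q$ such that
\begin{enumerate}[\upshape(a)]
\item $y$ is centred, $|\sigma(y^2)-1|\le\eps$ for all $\sigma$, and $\tn{\al(y)-y}\le\eps$;
\item $\|k\|\le2$, $\|\al(k)-k\|\le\eps$, and $d_\tau(|k|)\le\eps$ for all $\tau$;
\item in every unital representation, the spectrum of $k$ meets $[\frac12,2]$ and $[-2,-\frac12]$.
\end{enumerate}
Then there is a uniform $h$. If for every $\eps$ some unitary in $\Q^\al$ anticommutes with $y$ and $k$, then we can arrange that some unitary in $\Q^\al$ anticommutes with $h$.
\end{proposition}

\begin{proof}
Take $y_i,k_i$ for $\eps=1/i$. By Lemma \ref{L:fluct}, we can choose $N_i$ so that $Y_i=S_{N_i}(y_i)$ satisfies $\sup_\tau\|\al(Y_i)-Y_i\|_\tau\to0$, and so that the moments of $Y_i$ converge to the Gaussian moments uniformly in $\tau$.

Let $f(t)=2t/(1+t^2)$, and let $\nu$ be the image of the Gaussian law under $f$. This is a symmetric non-atomic measure on $[-1,1]$. By the method of moments, the laws of $f(Y_i)$ converge to $\nu$ uniformly in $\tau$. Since $f$ is a sum of two resolvents, the sequence $\al(f(Y_i))-f(Y_i)$ is negligible. If $L_i\to\infty$ slowly enough, then $h_i'=L_i^{-1}\sum_{l=0}^{L_i-1}\al^l(f(Y_i))$ differs from $f(Y_i)$ by a negligible sequence. Put
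\[
h_i=\chi\big(h_i'+4k_i^{(N_i+1)}\big),\qquad\text{where }\chi(t)=2\nu((-\infty,t])-1 .
\]
Then $\|\al(h_i)-h_i\|\to0$, and the laws of $h_i$ converge to $\lambda$ uniformly in $\tau$. By (c), the spectrum of $h_i$ contains $\pm1$ in every unital representation. If a unitary $v_i\in\Q^\al$ anticommutes with $y_i$ and $k_i$, then $v_i^{[N_i+1]}$ anticommutes with $h_i$, as $f$ and $\chi$ are odd.

To pass to the limit, we express uniformity by countably many relations in contractions. Let $U$ be a relatively open interval in $[-1,1]$ with rational endpoints and $\lambda(U)<1$, and let $g_U$ be a positive contraction in $C[-1,1]$ with open support $U$. For each $n$, choose $a\ll a'$ in $\Z^1_+$ with $\lambda(U)<d(a)$ and $d(a')<\lambda(U)+1/n$. For large $i$, Lemma \ref{L:comp} gives $x$ with
\[
x^*x=g_U(h_i),\qquad a'x=x .
\]
Next let $g_0\ll g$ be supported near $1$, or near $-1$, with $g_0$ non-zero at that endpoint. Then $g_0(h_i)$ is full, and $d_\tau(g_0(h_i))>1/n$ for some $n$ and all large $i$. Lemma \ref{L:comp} gives $x_1,\dots,x_n$ with
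\[
\sum_jx_j^*x_j=1,\qquad g(h_i)x_j=x_j .
\]
Use countably many such $g$, with supports shrinking to the endpoints. The $\eps$-test gives $h\in\Q^\al$ satisfying all these relations, together with an anticommuting unitary in the second case. The first relations show that each law of $h$ is at most $\lambda$ on intervals, and so equals $\lambda$. The second give fullness.
\end{proof}

\begin{proposition}\label{P:unif}
The algebra $\Q^\al$ contains a uniform element.
\end{proposition}

\begin{proof}
We verify the hypotheses of Proposition \ref{P:gauss}. Fix large integers $L$ and $n$.

\emph{The element $k$.} Choose a selfadjoint contraction $c\in\Z$ with $d(|c|)<L^{-4}$, and non-zero $b_\pm\in\Z_+$ with $cb_\pm=\pm b_\pm$. Use sites $(i,j)$ with $0\le i,j<L$, and put
\[
k_0=\max_i\min_jc^{(i,j)},\qquad k=\frac1L\sum_{l=0}^{L-1}\al^l(k_0).
\]
Then $\|\al(k)-k\|\le2/L$ and $d_\tau(|k|)\le1/L$. For $0\le l<L$, the element $\al^l(k_0)$ acts as $1$ on $\prod_{i,j}\al^i(b_+)^{(i,j)}$, as one sees from row $l$. It acts as $-1$ on $\prod_{i,j}\al^j(b_-)^{(i,j)}$, as one sees from column $l$. Both products are full, so (c) holds.

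\emph{The element $y$.} Choose $a_0\ll a_0'$ and $b_0\ne0$ in $\Z^1_+$ with $a_0'b_0=0$, $d(a_0)\ge\frac12$ and $n(L+1)(2d(b_0))^{L+1}<1$. Using the sites $0,\dots,L$, put
\[
b=\prod_lb_0^{(l)},\quad a=\prod_l\al^l(a_0)^{(l)},\quad a'=\prod_l\al^l(a_0')^{(l)},\quad s=\frac1{L+1}\sum_{l=0}^L\al^l(b).
\]
Then $a's=0$ and $n\,d_\tau(s)<d_\tau(a)$. Lemma \ref{L:comp} gives $x_1,\dots,x_n$ with $x_i^*x_j=\de_{ij}s$ and $a'x_i=x_i$. Let $w_i$ be the partial isometry in the polar decomposition of $x_i$, and put $\Delta(t)=\frac1n\sum_iw_itw_i^*$ for $t\in\her(s)$. This is a linear map into $\Q$. For selfadjoint $t$ we have
\[
t\Delta(t)=0,\qquad\tau(\Delta(t))=\tau(t),\qquad\tau(\Delta(t)^2)=\tau(t^2)/n .
\]
In particular $t-\Delta(t)$ is centred. Put
\[
p=\Big(\frac1{L\tr(b)}\sum_{l=0}^{L-1}\al^l(b)\Big)^{1/2},\qquad y=p-\Delta(p),\qquad t=\al(p)-p .
\]
Then $\sigma(p^2)=1$ and $\sigma(y^2)=1+1/n$. The Powers-St\o rmer inequality gives $\sigma(t^2)\le\sigma(|\al(p^2)-p^2|)\le2/L$. Finally,
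\[
\al(y)-y=\big(t-\Delta(t)\big)+\big(\Delta\al(p)-\al\Delta(p)\big).
\]
By Lemma \ref{L:fluct}(iii), the first bracket has $\tn{\cdot}\le2L^{-1/2}$. By Lemma \ref{L:fluct}(ii), the second has $\tn{\cdot}\le7n^{-1/2}$. So (a) holds for large $L$ and $n$.
\end{proof}

\subsection{Invariant noncommutativity}

The next result turns an arbitrary subequivalence into an almost invariant one.

\begin{proposition}\label{P:move}
Let $r\ll e$ and $q$ be positive contractions in $\Q^\al$ with $eq=0$. Suppose that $v\in\Q$ satisfies $v^*v=e$ and $qv=v$. Given $\eps>0$, for all large $N$ there is $x\in\Q$ such that, with $R=r^{[N]}$,
\[
e^{[N]}x=0,\qquad xe^{[N]}=x,\qquad\|x^*x-R^2\|<\eps,\qquad\|\al(x)-x\|<\eps .
\]
\end{proposition}

\begin{proof}
Fix $L$ with $32/L<\eps^2$, and put $J=2L$. Let $p(\zeta)=\sum_{j=1}^Ja_j\zeta^j$, where $a_j=2(J+1-j)/(J(J+1))$. Then $p(1)=1$. Positivity of the Fej\'er kernel gives $\operatorname{Re}p\ge-1/J$ on the closed unit disc. For $0\le l,l'\le L$, put
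\[
v_l=\al^l(v),\qquad k_{l,l'}=\mu_N(v_l^*v_{l'}),\qquad T_l=\sum_{j=1}^Ja_j^{1/2}\binom Nj^{-1/2}\sum_{I\subseteq[N],\,|I|=j}v_l^I .
\]

The closed right ideal generated by $e^{[N]}$ contains $R$. It is stable under left multiplication by the $k_{l,l'}$, because $v_l^*v_{l'}\in\her(e)$. Let $\xi,\xi'$ lie in this right ideal. If $i\in I\setminus I'$, then $v_l^I\xi\in q^{(i)}\Q$ and $v_{l'}^{I'}\xi'\in\ol{e^{(i)}\Q}$. So terms with $I\ne I'$ are orthogonal. Counting tuples of sites with a repetition, we obtain
\begin{equation}\label{eq:gram}
(T_l\xi)^*(T_{l'}\xi')=\xi^*K_{l,l'}\xi',\qquad\text{where }\|K_{l,l'}-p(k_{l,l'})\|\le J^2/N .
\end{equation}
Put
\[
G=\sum_{l,l'=0}^{L-1}p(k_{l,l'}),\qquad x=\Big(\sum_{l=0}^{L-1}T_l\Big)\max(G,L/2)^{-1/2}R .
\]
The first two relations of the statement are clear.

Now regard everything as a sequence in $N$, modulo null sequences. The $k_{l,l'}$ then generate a commutative unital C*-algebra $C$. By \eqref{eq:gram}, we have $x^*x=Rg_1R$ and $(\al(x)-x)^*(\al(x)-x)=Rg_2R$ with $g_1,g_2\in C$. Since $k_{l,l}=\mu_N(e)$ and $\mu_N(e)R=R$, the norm of $gR$, for $g\in C$, is at most the maximum of $|\chi(g)|$ over the characters $\chi$ with $\chi(k_{0,0})=1$.

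For such $\chi$, the matrix $(p(\chi(k_{l,l'})))_{l,l'}$ is the Gram matrix of unit vectors $\zeta_0,\dots,\zeta_L$, by the Schur product theorem. Put $\zeta=\sum_{l<L}\zeta_l$ and $\zeta'=\sum_{l>0}\zeta_l$. Then $\|\zeta\|^2=\chi(G)\ge L-L^2/J=L/2$, and likewise $\|\zeta'\|^2\ge L/2$. Also $\|\zeta-\zeta'\|\le2$. Therefore
\[
\chi(g_1)=1,\qquad\chi(g_2)=\Big\|\frac{\zeta'}{\|\zeta'\|}-\frac\zeta{\|\zeta\|}\Big\|^2\le\frac{32}L,
\]
and the proof is complete.
\end{proof}

\begin{theorem}\label{T:tensor}
There is a unital $*$-homomorphism $\Z\to\Q^\al$.
\end{theorem}

\begin{proof}
\emph{Step 1: some uniform element anticommutes with a unitary of $\Q^\al$.}
Let $h$ be uniform. Choose functions $r_0\ll r\ll e$ of $h$ supported in $[-1,-\frac12]$, with $r_0=1$ near $-1$. Choose functions $q_0\ll q$ of $h$ supported in $[\frac18,1]$, where $q_0$ has open support $(\frac14,1]$. Then $q_0$ is full and $d_\tau(e)<d_\tau(q_0)$. So Lemma \ref{L:comp} provides the element $v$ required in Proposition \ref{P:move}. Take $x$ from that proposition, with $\eps<\frac12$ and $N$ large, and put $R_0=r_0^{[N]}$ and $x_0=xR_0$. Then $x_0^2=0$, and
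\[
(1-\eps)R_0^2\le x_0^*x_0\le(1+\eps)R_0^2,\qquad(\al(x_0)-x_0)^*(\al(x_0)-x_0)\le\eps^2R_0^2 .
\]

By \eqref{eq:cond}, the number $\kappa=\tau(R_0^2)=(\int r_0^2\,d\lambda)^N$ does not depend on $\tau$. Put $k=x_0+x_0^*$ and $y=(2\kappa)^{-1/2}k$. The invariant unitary $\exp(i\pi e^{[N]})$ anticommutes with $y$ and with $\al(y)$. Hence $y$ and $\al(y)-y$ are centred. We have $|\sigma(y^2)-1|\le\eps$ and $\tn{\al(y)-y}\le\|\al(y)-y\|_T\le\eps$.

Moreover $\|\al(k)-k\|\le2\eps$ and $d_\tau(|k|)\le2\cdot4^{-N}$. Since $R_0$ is a unit for a full element, $k$ has norm at least $(1-\eps)^{1/2}$ in every unital representation. Its spectrum there is symmetric. Proposition \ref{P:gauss} completes this step.

\smallskip
\emph{Step 2: $\Q^\al$ has no characters.}
Let $h$ be uniform, and let $w\in\Q^\al$ be a unitary with $wh=-hw$. Put $\theta=1/32$. Choose functions $r\ll e$ of $h$ supported in $[-\frac18,\frac18]$, with $r=1$ on $[-\theta,\theta]$, and choose $q_0\ll q$ as before. Lemma \ref{L:comp} and Proposition \ref{P:move} give $N$ and an almost invariant $x$ with $x^2=0$ and $x^*x\ge R^2-\eps$.

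Consider the Jordan-Wigner elements $\gamma_k=w^{[k-1]}h^{(k)}$ for $k\le N$. For $k\ne l$ we have $\gamma_k^*\gamma_l=-\gamma_l\gamma_k^*$. The element $\Sigma=\sum_k(h^2)^{(k)}$ commutes with every $\gamma_k$ and with $W=w^{[N]}$. Hence $\gamma=\max(\Sigma,\theta^2)^{-1/2}\sum_k\gamma_k\in\Q^\al$ satisfies
\[
W\gamma=-\gamma W,\qquad\tfrac12(\gamma^*\gamma+\gamma\gamma^*)=\min(\Sigma/\theta^2,1)\ge1-R^2 .
\]
The $\eps$-test gives $x,\gamma\in\Q^\al$ and a unitary $W\in\Q^\al$ such that
\[
x^2=0,\qquad W\gamma=-\gamma W,\qquad\tfrac12(\gamma^*\gamma+\gamma\gamma^*)+x^*x\ge1 .
\]
A character would vanish on $x$ and $\gamma$, which is impossible.

\smallskip
Thus $C=\ca(x,\gamma,W)$ has no characters. Its copies on the sites give a unital $*$-homomorphism $C^{\otimes\infty}\to\Q^\al$, and Theorem \ref{T:quoted}(ii) finishes the proof.
\end{proof}

\section{Crossed products by the integers}\label{S:cross}

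Let $A$ be a separable unital C*-algebra with $\nd A\le m$, and let $\al$ be an automorphism of $A$. Put $B=A\rtimes_\al\bZ$ and $D=A_\om\cap A'$. The sets $\G_d$ refer to $B$. Note that $\G_d\cap A_\om\subseteq D^\al$. We put
\[
d_0=24(m+1)^2,\qquad L_0=3(m+1)^2 .
\]

\subsection{Regions of multiplicity one}

Let $H\subseteq A$ be a hereditary subalgebra, and let $K$ be a compact set of characters of $H$. The character space of $H$ has dimension at most $m$, because $H/[H,H]$ has nuclear dimension at most $m$.

Each $x\in K$ extends uniquely to a pure state $\varphi_x$ of $A$, with GNS representation $\pi_x$. As $\pi_x(H)$ is one-dimensional, $\pi_x(A)$ contains the compact operators, and distinct points give inequivalent representations. Choose $k\in H^1_+$ with $x(k)=1$ on $K$. Then $\hat y(x):=\varphi_x(y)=x(kyk)$ defines $\hat y\in C(K)$ for every $y\in A$. The same formula shows that
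\[
\rho\colon D\to C(K)_\om,\qquad\rho((y_n)_n)=(\hat y_n)_n,
\]
is a unital $*$-homomorphism.

The map $\rho$ is surjective. Indeed, let $I\subseteq J$ be the ideals of $A$ generated by $[H,H]$ and $H$. The spectrum of $J/I$ is the character space of $H$. So a function $f\in C(K)$ extends to a central multiplier of $J/I$ of the same norm. Multiply it by an element of a quasicentral approximate unit of $J$, lift the product to $A$, and multiply by $1-e$, where $e$ belongs to a quasicentral approximate unit of $I$. This gives arbitrarily central elements $y$ with $\|y\|\le\|f\|$ and with $\hat y$ arbitrarily close to $f$.

Our goal is an element $z\in\G_{d_0}\cap A_\om$ with $\rho(z)=1$. Call $x$ \emph{periodic} if $\pi_x\al^p\simeq\pi_x$ for some $p\ge1$.

\begin{lemma}\label{L:per}
Let $K_0\subseteq K$ be a closed set of periodic points. For every $(F,\eps)$ there is $z\in A^1_+$ that has $2m+4$ colours at $(F,\eps)$ and satisfies $\hat z>1-\eps$ on $K_0$.
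\end{lemma}

\begin{proof}
For $a\in A_+$ put $C=\ol{aBa}$, and let $I_a\subseteq J_a$ be the ideals of $B$ generated by $[C,C]$ and $C$. Then $J_a/I_a$ is Morita equivalent to $C/[C,C]=C_0(W)$. The dual action makes $W$ a $\bT$-space, and $C_0(W/\bT)$ is a quotient of $\ol{aAa}$. The Hurewicz formula gives $\dim W\le m+1$. Both ideals are invariant under the dual action, so they have approximate units in $A$. Lemma \ref{L:subq} gives $z_a\in\G_{m+2}\cap A_\om$ with $(1-z_a)J_a\subseteq(I_a)_\om$.

Let $x$ have minimal period $p$. Then $\bigoplus_{l=0}^{p-1}\pi_x\al^l$ extends to a representation $\Pi$ of $B$. If $\ker\pi_x\al^l\subseteq\ker\pi_x$ for some $0<l<p$, then the kernels are equal by periodicity. The two representations are then equivalent, since they contain the compacts, and this is a contradiction. As $\ker\pi_x$ is prime, $\pi_x$ does not vanish on $\bigcap_{0<l<p}\ker\pi_x\al^l$. So there is a selfadjoint $a'\in A$ such that $\Pi(a')$ is a rank-one projection in the summand $\pi_x$.

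Choose $a''$ within $\frac14$ of $a'$ from a fixed countable dense set of selfadjoint elements, and put $a=(a''-\frac12)_+$. Then $\Pi(a)$ has rank one and $\pi_x(a)\ne0$. Hence $\varphi_x$ extends to a state of $B$ that vanishes on $I_a$ and has norm one on $J_a$.

Apply Theorem \ref{T:sum}, with tolerance $\eps/2$, to a sequence in which each of these countably many $z_a$ occurs infinitely often. When $z^{(k)}=z_a$, require also that $\dist((1-y_k)b,I_a)<1/k$ for the first $k$ terms $b$ of a dense sequence in $J_a$. Then $\sup_k\hat y_k(x)=1$ for every periodic $x$. By compactness of $K_0$, the element $z=1-r_N$ works for large $N$.
\end{proof}

A set is \emph{independent} for a relation if no two of its points, equal or not, are related.

\begin{lemma}\label{L:sep}
Let $R\in\bN$, let $F\subseteq A$ be finite, and let $\eps>0$. There is a closed symmetric relation $\R$ on $K$ with the following properties.
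\begin{enumerate}[\upshape(i)]
\item Each point is related to at most $2R$ points, and a point related to itself is periodic.
\item For every closed independent set $V$ there is $y\in A^1_+$ that commutes with $F$ up to $\eps$ and satisfies $\hat y>1-\eps$ and $\widehat{\al^l(y)}<\eps$ on $V$, for $1\le l\le R$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $F=F^*$ consists of $r$ unitaries. For $b\in A^1_+$ and $\de>0$, put
\[
\Phi(b)=\sum_{n\ge0}(2r)^{-n}\sum_{w}wbw^*,\qquad y_b=\frac{\log(1+\Phi(b)/\de)}{\log(1+2/\de)},
\]
where $w$ runs over the $r^n$ words of length $n$ in $F$. Then $b\le\Phi(b)\le2$, and $u\Phi(b)u^*\le2r\Phi(b)$ for $u\in F$. The logarithm is operator monotone. Hence we can fix $\de$ so small that, for every $b$ and every state $\varphi$,
\[
\|[y_b,u]\|<\eps,\qquad\varphi(b)=1\Rightarrow\varphi(y_b)>1-\eps,\qquad\varphi(\Phi(b))\le\de\Rightarrow\varphi(y_b)<\eps .
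\]

For a closed set $V\subseteq K$, choose $b_V\in H^1_+$ such that the pure states taking the value $1$ at $b_V$ are exactly the $\varphi_x$ with $x\in V$. To do so, lift a function that peaks exactly on $V$, and multiply on both sides by $(1-h)^{1/2}$, where $h$ is a strictly positive contraction in $[H,H]$. Put
\[
m_l(V,x')=\lim_n\varphi_{x'}\al^l(\Phi(b_V^n)).
\]
The limit is decreasing, so this function is upper semicontinuous in $x'$.

In an irreducible representation $\pi$, the powers $b_V^n$ converge strongly to the projection onto the GNS vector of $x$ if $\pi\simeq\pi_x$ with $x\in V$, and to zero otherwise. Thus $m_l(V,x')$ equals $m_l(\{x\},x')$ if some $x\in V$ has $\pi_x\simeq\pi_{x'}\al^l$, and it is zero otherwise. There is at most one such $x$ in $K$.

Let $\R_l=\{(x,x')\mid m_l(\{x\},x')\ge\de\}$. If $(x,x')$ is a limit of points of $\R_l$, then $m_l(V,x')\ge\de$ for every closed neighbourhood $V$ of $x$. By uniqueness, $(x,x')\in\R_l$, so $\R_l$ is closed. Let $\R$ be the union of $\R_1,\dots,\R_R$ and their inverses. Then (i) holds.

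If $V$ is closed and independent, then $m_l(V,x')<\de$ for $x'\in V$ and $1\le l\le R$. By compactness, some $b=b_V^n$ has $\varphi_{x'}\al^l(\Phi(b))<\de$ for all these $x'$ and $l$. Then $y_b$ satisfies (ii).
\end{proof}

The next lemma is a variant of a colouring theorem of van Douwen \cite{vD93}.

\begin{lemma}\label{L:col}
Let $\R$ be a closed, symmetric, irreflexive relation on a compact metrisable space $K'$ of dimension at most $m$. Suppose that each point is related to at most $2R$ points. Then $K'$ is a union of $2R(m+1)+1$ closed independent sets.
\end{lemma}

\begin{proof}
Cover $K'$ by finitely many closed independent sets $O_1,O_2,\dots$. Suppose that $O_1\cup\dots\cup O_{i-1}$ is covered by $2R(m+1)+1$ closed independent sets $V_c$, and that each point lies in at most $m+1$ of them. Each point is then related to points of at most $2R(m+1)$ of the $V_c$. So $O_i$ is covered by closed sets $W_c\subseteq O_i\setminus\R(V_c)$.

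The sets $V_c\cup W_c$ are closed and independent, so they have independent open neighbourhoods. Shrink these to a closed cover of $O_1\cup\dots\cup O_i$ in which each point lies in at most $m+1$ sets, and continue.
\end{proof}

\begin{proposition}\label{P:low}
There is $z\in\G_{d_0}\cap A_\om$ with $\rho(z)=1$.
\end{proposition}

\begin{proof}
Let $\I=\bigcap_{l\in\bZ}\ker(\rho\circ\al^l)$. Then $D/\I=C(Y)$ is commutative, and $\al$ induces a homeomorphism of $Y$. The quotient $C(K)_\om=C(Y_0)$ corresponds to a closed set $Y_0\subseteq Y$. Fix an even integer $R$, and put $\kappa=2R(m+1)+1$. Call a subset of $Y$ \emph{separated} if it is disjoint from its translates by $\al^l$ for $0<|l|\le R$.

\smallskip
\emph{Step 1: a separated cover.}
Let $F_n\subseteq A$ and $F_n'\subseteq B$ be increasing finite sets with dense unions. Apply Lemma \ref{L:sep} to $(F_n,1/n)$ to obtain a relation on $K$. Apply Lemma \ref{L:per}, at $(F_n',1/n)$, to the closed set of points related to themselves, and call the result $z_n$. Then
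\[
z_0=(z_n)_n\in\G_{2m+4}\cap A_\om .
\]
Put $r=1-z_0$. The relation is irreflexive on $\{\hat z_n\le1-1/n\}$. So Lemma \ref{L:col} covers this set by $\kappa$ closed independent sets, and Lemma \ref{L:sep}(ii) gives corresponding elements $y_{c,n}$. Put $y_c=(y_{c,n})_n\in D$, and
\[
o_c=y_c\prod_{l=1}^R(1-\al^l(y_c))\in C(Y).
\]
Each set $\{o_c>\frac12\}$ is separated. Moreover $r\prod_c(1-o_c)$ vanishes on $Y_0$. Thus $r$ vanishes on $Y_0\setminus Y'$, where $Y'=\{y\in Y_0\mid\max_co_c(y)=1\}$.

\smallskip
\emph{Step 2: $m+1$ markers.}
As $\dim K\le m$, every map $K\to\bR^{m+1}$ is within $2\eta$ of one that avoids the open ball of radius $\eta$ about the origin. Hence the $(m+1)$-tuples with no common zero are open and dense in $C(Y_0,\bR)^{m+1}$. We can therefore choose $f_{j,c}\in C(Y,\bR)$, for $0\le j\le m$ and $c\le\kappa$, such that $\|f_{j,c}-(o_c-\frac34)\|<\frac14$ and such that
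\[
\al^{l_0}(f_{0,c_0}),\ \dots,\ \al^{l_m}(f_{m,c_m})\quad\text{have no common zero on }Y_0
\]
whenever $c_j\le\kappa$ and $|l_j|\le\kappa R$. Indeed, these are finitely many open dense conditions. Consequently, for each $y\in Y_0$ there is $j$ such that no $\al^l(f_{j,c})$ with $|l|\le\kappa R$ vanishes at $y$.

For fixed $j$, define open sets recursively by
\[
U_c=\{f_{j,c}>0\}\cap\bigcap_{c'<c,\,|l|\le R}\al^l(W_{c'}),\qquad W_c=\{f_{j,c}<0\}\cup\bigcup_{c'<c,\,|l|\le R}\al^l(U_{c'}).
\]
By induction, $U_c\cap W_c=\emptyset$. Also by induction, $U_c\cup W_c$ contains every point at which no $\al^l(f_{j,c'})$ with $c'\le c$ and $|l|\le cR$ vanishes. The set $U^{(j)}=\bigcup_cU_c$ is separated.

Let $y\in Y'$, choose $j$ as above, and choose $c$ with $o_c(y)=1$. Then $f_{j,c}(y)>0$, so $y$ lies in $U_c$ or in some $\al^l(U_{c'})$ with $|l|\le R$. By compactness, there are positive contractions $u_j\in C(Y)$ supported in $U^{(j)}$ such that $\sum_j\sum_{|l|\le R}\al^l(u_j)\ge1$ on $Y'$.

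\smallskip
\emph{Step 3: towers.}
Let $\Omega\supseteq\bZ$ be the dyadic odometer. Put $\vartheta(l)=(1-2|l|/R)_+$. For $0\le j\le m$ and $s\in\{0,\pm R/2,\pm R\}$, define order zero maps $C(\Omega)\to C(Y)$ by
\[
\Psi'_{j,s}(f)=\sum_l\vartheta(l-s)f(l)\,\al^l(u_j).
\]
They are equivariant up to $2/R$ in norm, and $t=\sum_{j,s}\Psi'_{j,s}(1)\ge1$ on $Y'$. Put $\Psi_{j,s}=r\max(1,t)^{-1}\Psi'_{j,s}$. These $5(m+1)$ order zero maps are equivariant up to $12(m+1)/R$. The sum of their values at $1$ is at most $r$, and equals $r$ on $Y_0$.

Let $D_0\subseteq D$ be a separable unital invariant subalgebra containing $r$ and lifts of the $u_j$. Averaging a quasicentral approximate unit of $D_0\cap\I$ over $\al$ and applying the $\eps$-test gives an invariant $e\in\I^1_+\cap D_0'$ that acts as a unit on $D_0\cap\I$. Then $x+\I\mapsto(1-e)x$ is an equivariant order zero lift on the image of $D_0$, and it maps $r$ below $r$.

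Compose the $\Psi_{j,s}$ with this lift, let $R\to\infty$, and apply the $\eps$-test. We obtain $z_0\in\G_{2m+4}\cap A_\om$ and equivariant order zero maps $\Psi_i\colon C(\Omega)\to D$, for $i\le5(m+1)$, such that
\[
z=z_0+\sum_i\Psi_i(1)\le1\qquad\text{and}\qquad\rho(z)=1 .
\]

Each $\Psi_i$ induces an order zero map $(C(\Omega)\otimes A)\rtimes\bZ\to B_\om$ whose range contains $\Psi_i(1)B$. The diagonal action on $C(\Omega)\otimes A$ has Rokhlin dimension zero. By Theorem \ref{T:quoted}(iii) and Lemma \ref{L:crit}, we have $\Psi_i(1)\in\G_{4(m+1)}$. Since $2m+4+20(m+1)^2\le d_0$, the proof is complete.
\end{proof}

\subsection{Regions of higher multiplicity}

We first record a consequence of the sum theorem.

\begin{lemma}\label{L:copies}
Let $S\subseteq D$ be a separable unital invariant subalgebra, let $z\in S\cap\G_d$, and let $N\in\bN$. There are unital equivariant $*$-homomorphisms $\iota_1,\dots,\iota_N\colon S\to D$ with commuting ranges, such that $1-\prod_k(1-\iota_k(z))\in\G_{2d}$.
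\end{lemma}

\begin{proof}
Fix representing sequences for a countable dense invariant $\mathbb{Q}[i]$-$*$-subalgebra of $S$ containing $z$. Fix increasing finite sets $F_i\subseteq B$ with dense union. For each $i$, choose $n_1(i),\dots,n_N(i)$ by Theorem \ref{T:sum} at $(F_i,1/i)$, with every $z^{(k)}$ equal to $z$.

We may require in addition that the terms of index $n_k(i)$ satisfy the first $i$ algebraic, equivariance and centrality relations up to $1/i$. We may also require that, for the first $i$ elements, they commute up to $1/i$ with the terms of index $n_l(i)$ for $l<k$. Each requirement holds on a member of $\om$. Put $\iota_k(x)=(x_{n_k(i)})_i$.
\end{proof}

\begin{lemma}\label{L:squares}
Let $C$ be separable, without characters, and with $\nd C\le m$. Every $y\in C^1_+$ is a limit of sums of $3(m+1)$ elements $x^*x$, with $x\in C$ and $x^2=0$.
\end{lemma}

\begin{proof}
Choose $(m+1)$-coloured approximations whose first maps $\psi_j$ are asymptotically of order zero \cite[Proposition 3.2]{WZ10}. Their compressions to the one-dimensional summands induce order zero maps into commutative algebras. These maps vanish, because $C$ has no characters. So we may discard those summands.

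A positive matrix of size at least two is a sum of three terms $s^*s$ with $s^2=0$. To see this, split an eigenbasis into three parts, each containing at most half of the vectors, and move each part into its complement. Apply this to $\psi_j(y)$, and put $x=\phi_j^{1/2}(s)$.
\end{proof}

The following construction is adapted from \cite{RT17}. If $H$ is a finite direct sum of hereditary subalgebras of $A$, then $D$ acts on $H$ componentwise, with values in $H_\om$.

\begin{lemma}\label{L:corner}
Let $F\subseteq A$ be finite and let $\eps>0$. For $0\le j\le m$ there are finite direct sums $H_j$ of hereditary subalgebras of $A$, elements $a_j\ll k_j$ in $(H_j)^1_+$, and order zero maps $\Xi_j\colon H_j\to A$ such that
\begin{enumerate}[\upshape(i)]
\item $\|[\Xi_j(x),b]\|\le\eps\|x\|$ for $x\in H_j$ and $b\in F$;
\item $\|1-\sum_j\Xi_j(a_j)^2\|<\eps$;
\item $\Xi_j(x)$ is a finite sum of components of $x$, multiplied on both sides by fixed elements of $A$.
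\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{L:crit} for the algebra $A$, we can write $1=\sum_jz_j$, where each $z_j\in D$ is as in Lemma \ref{L:struct}. Fix $j$, and fix $\eta>0$ with $2(m+1)\eta<\eps$. By \eqref{eq:absorb} and functional calculus, for each $b$ there is $y_b\in\E$ with $b\phi(p^{1/2})=\phi(y_b)=\phi(p^{1/2})b$.

Work at a coordinate $n$, which we suppress. Let $e^i_{st}$ be matrix units for $E$, and put $w_i=\phi(e^i_{11})$ and $\pi=\pi_\phi$. For $x=(x_i)_i$ in $H=\bigoplus_i\her((w_i-\eta)_+)$, put
\[
\tilde x=\sum_{i,s}\pi(e^i_{s1})x_i\pi(e^i_{1s}),\qquad\Xi(x)=\pi(p^{1/2})\tilde x .
\]
The map $x\mapsto\tilde x$ is a $*$-homomorphism that commutes with $\pi(E)$, so $\Xi$ has order zero. On $H$ we may replace $\pi$ by $g(\phi)$, where $g=1$ on $[\eta,1]$. This gives (iii).

We have $\Xi(x)=\phi(p^{1/2})\tilde{x}'$, where $x_i'=w_i^{-1}x_i$ and $\|x'\|\le\|x\|/\eta$. Hence $\|b\,\Xi(x)-\pi(y_b)\tilde x\|\le\|b\phi(p^{1/2})-\phi(y_b)\|\,\|x\|/\eta$. The same estimate holds on the other side, so (i) holds for $\om$-almost all $n$.

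Finally, $a=((w_i-2\eta)_+^{1/2})_i$ has a local unit in $H$, and $\Xi(a)^2=(\phi-2\eta)_+(p)$ is within $2\eta$ of $\phi(p)$. This gives (ii).
\end{proof}

\begin{lemma}\label{L:wit}
\mbox{}
\begin{enumerate}[\upshape(i)]
\item There are $z\in\G_{2d_0}\cap A_\om$ and square-zero $x_1,\dots,x_{L_0}\in D$ with $1-z=\sum_ix_i^*x_i$.
\item Let $y,e\in D^1_+$. Suppose that $y$ is dominated by a finite sum of elements $v^*v$, where $v\in D$, $v^2=0$ and $ev=v=ve$. Then $y$ is a sum of $L_0$ such elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $(F,\eps)$ and the data of Lemma \ref{L:corner}. Suppose that $y\in D^1_+$, and that there are hereditary subalgebras $C_{j,n}\subseteq H_j$ with
\begin{equation}\label{eq:high}
ya_j^2\in{\prod}_\om[C_{j,n},C_{j,n}]\qquad(0\le j\le m).
\end{equation}
Lemma \ref{L:squares} writes $ya_j^2$ as a sum of $3(m+1)$ elements $x'^*x'$, with $x'\in\prod_\om C_{j,n}$ and $x'^2=0$. The $L_0$ elements $x=\Xi_j(x')$ are square-zero contractions that commute with $F$ up to $\eps$. Moreover $\sum x^*x=y\sum_j\Xi_j(a_j)^2$ is within $\eps$ of $y$. By the $\eps$-test, it remains to arrange \eqref{eq:high} suitably in each case.

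(i) For each summand of each $H_j$, consider the compact set of characters that take the value $1$ at $k_j$. Proposition \ref{P:low} applies to each of these finitely many sets. Combining the results by Theorem \ref{T:sum}, at finer and finer tolerances, gives $z\in\G_{2d_0}\cap A_\om$ with $\rho(z)=1$ for all of them. Then \eqref{eq:high} holds for $y=1-z$ and $C_{j,n}=H_j$.

(ii) Lift $e'=ek_j^2\in(H_j)_\om$ to positive contractions $e_n'$. The element $e'$ is a unit for the finitely many square-zero elements $va_j$. So they lie in $\prod_\om C_{j,n}$, where $C_{j,n}=\her((e_n'-1+\eta_n)_+)$ and $\eta_n\to_\om0$ slowly enough. They have square-zero lifts, and therefore lie in $\prod_\om[C_{j,n},C_{j,n}]$. This algebra is hereditary in $(H_j)_\om$, so \eqref{eq:high} follows. Finally $e$ acts as a unit on $\prod_\om C_{j,n}$. Thus $ex=x=xe$, by Lemma \ref{L:corner}(iii).
\end{proof}

In Lemma \ref{L:wit}(i), the $x_i$ need not commute with $z$. We repair this by making $z$ vary slowly over many scales.

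\begin{proposition}\label{P:cut}
There are $c\in D^\al$ with $1-c\in\G_{4d_0}$, and square-zero elements $x_1,\dots,x_{2L_0}\in D$ that commute with $c$, such that $\sum_ix_i^*x_i=c^2$.
\end{proposition}

\begin{proof}
Fix a small $\de>0$, and choose $N$ with $(1-\de)^N<\de$. Apply Lemma \ref{L:copies} to $\de z$ and to a subalgebra containing the elements of Lemma \ref{L:wit}(i). We obtain commuting systems $(z_k,x_{k,i})$ for $k\le N$, such that $c=\prod_k(1-\de z_k)$ satisfies $1-c\in\G_{4d_0}$. The element $c_k=\prod_{l\ne k}(1-\de z_l)$ commutes with the $x_{k,i}$, and $\|c-c_k\|\le\de$.

Choose a partition of unity $(f_\nu)_{\nu\ge0}$ on $[0,1]$, with $f_\nu$ supported in $[(10\nu-1)\de,(10\nu+11)\de]$. For $\nu\ge1$, choose functions $g_\nu$ and $e_\nu$ with values in $[0,1]$ as follows. The function $g_\nu$ equals $1$ within $\de$ of that interval and vanishes at distance $2\de$ and beyond. The function $e_\nu$ equals $1$ within $3\de$ of it and vanishes at distance $4\de$ and beyond.

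The elements $v=g_\nu(c_k)x_{k,i}$ are square-zero, and they satisfy $e_\nu(c)v=v=ve_\nu(c)$. Moreover
\[
\sum_{k,i}v^*v=\sum_kg_\nu(c_k)^2(1-z_k).
\]
We compute in the commutative algebra generated by the $z_k$. On the support of $f_\nu(c)$ every $g_\nu(c_k)$ equals $1$. There the $z_k$ are not all equal to $1$, because $c>\de$. By compactness, the sum dominates a positive multiple of $f_\nu(c)$.

Lemma \ref{L:wit}(ii) now gives $c^2f_\nu(c)=\sum_{i\le L_0}x_{\nu,i}'^*x_{\nu,i}'$, where the $x_{\nu,i}'$ are square-zero and have $e_\nu(c)$ as a unit. The $e_\nu(c)$ with $\nu$ of equal parity are orthogonal. Summing over even and over odd $\nu\ge1$ separately gives $2L_0$ square-zero contractions $x_i$. They commute with $c$ up to $20\de$, and $\|c^2-\sum_ix_i^*x_i\|\le(11\de)^2$. Let $\de\to0$ and apply the $\eps$-test.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{T:main}
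Let $\al$ be an automorphism of a separable C*-algebra $A$ with $\nd A\le m$. Then $\nd(A\rtimes_\al\bZ)+1\le200(m+1)^2$.
\end{theorem}

\begin{proof}
After unitising, we are in the setting of this section. Let $P$ be the universal unital C*-algebra generated by elements $s_{i,l}$, for $i\le2L_0$ and $l\in\bZ$, subject to
\[
s_{i,l}^2=0,\qquad\sum_is_{i,l}^*s_{i,l}=1 .
\]
It has no characters, and it carries the shift automorphism.

Take $c$ and $x_i$ from Proposition \ref{P:cut}. The element $c$ is central in the algebra generated by $c$ and the $\al^l(x_i)$. In an irreducible representation of this algebra, $c$ is a scalar $t>0$, and the elements $t^{-1}\al^l(x_i)$ satisfy the relations of $P$. Hence there is an equivariant order zero map $\Psi\colon P\to D$ with $\Psi(1)=c$ and $\Psi(s_{i,l})=\al^l(x_i)$.

For $N\in\bN$, apply Lemma \ref{L:copies} to $z=1-c$ and $S=\ca(1,\Psi(P))$. The product of the maps $\iota_k\Psi$ is an equivariant order zero map
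\[
\Psi_N\colon P^{\otimes N}\to D\qquad\text{with}\qquad1-\Psi_N(1)\in\G_{8d_0}.
\]
The number of colours does not depend on $N$.

By Theorem \ref{T:tensor} and nuclearity of $\Z$, there are unital c.p.\ maps from $\Z$ into the algebras $P^{\otimes N}$ that are asymptotically multiplicative and asymptotically invariant. Compose them with the $\Psi_N$ and apply the $\eps$-test. We obtain an order zero map $\Theta\colon\Z\to D^\al$ with $1-\Theta(1)\in\G_{8d_0}$.

The range of $\Theta$ commutes with $B$. So $\Theta$ induces an order zero map $\Z\otimes B\to B_\om$ whose range contains $\Theta(1)B$. As $B$ is nuclear, Theorem \ref{T:quoted}(i) and Lemma \ref{L:crit} give $\Theta(1)\in\G_2$. Thus $1\in\G_{8d_0+2}$. Since $8d_0+2\le200(m+1)^2$, Lemma \ref{L:struct} completes the proof.
\end{proof}

\section{Applications}\label{S:app}

\subsection{Fell bundles}

\begin{theorem}\label{T:fell}
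Let $G$ be a group with a subnormal series of length $\ell$ whose factors are cyclic. Let $C$ be the C*-algebra of a separable Fell bundle $\{B_g\}_{g\in G}$. Then
\[
\nd C+1\le\big(800\,(\nd B_e+1)\big)^{2^\ell}.
\]
\end{theorem}

\begin{proof}
Let $N$ be a normal subgroup of $G$ such that $\Gamma=G/N$ is cyclic. The compact group $\hat\Gamma$ acts on $C$. Since $G$ is amenable, the fixed point algebra $C_0$ is the C*-algebra of the bundle restricted to $N$. By induction on $\ell$, it suffices to show that $\nd C+1\le800(\nd C_0+1)^2$.

The algebra $C\rtimes\hat\Gamma$ is the fixed point algebra of $C\otimes\K(\ell^2\Gamma)$ under the diagonal action. Its corners $C_0\otimes e_{g,g}$ generate ideals $I_g$ that are Morita equivalent to $C_0$, and the sum of these ideals is dense. A finite sum of the $I_g$ has a composition series whose factors are quotients of the $I_g$. By Corollary \ref{C:ext} and passage to the limit,
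\[
\nd(C\rtimes\hat\Gamma)+1\le2(\nd C_0+1).
\]
By Takai duality, $C$ is stably isomorphic to $(C\rtimes\hat\Gamma)\rtimes\Gamma$. This is a quotient of a crossed product of $C\rtimes\hat\Gamma$ by $\bZ$, so Theorem \ref{T:main} applies.
\end{proof}

This covers all crossed products by polycyclic groups, including twisted and partial ones.

\subsection{Nica-Pimsner algebras}

We use the notation of \cite[Section 2]{DK23}. Let $X=\{X_{\un n}\}_{\un n\in\bZ_+^d}$ be a compactly aligned product system with separable fibres and coefficients in $A$. Let $(\pi,t)$ be its universal Nica-covariant representation, with induced maps $\psi_{\un n}\colon\K(X_{\un n})\to\NT_X$. The algebra $\NT_X$ carries a gauge action of $\bT^d$. Its fixed point algebra is the closure of the increasing union of the cores
\[
B_{[\un0,\un m]}=\operatorname{span}\{\psi_{\un n}(\K(X_{\un n}))\mid\un n\le\un m\}.
\]

\begin{theorem}\label{T:NT}
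Every quotient $C$ of $\NT_X$ satisfies
\[
\nd C+1\le\big(1600\,(\nd A+1)\big)^{2^d}.
\]
If the left actions are by compacts, then also $\nd A\le\nd\NT_X$.
\end{theorem}

\begin{proof}
List the $\un n\le\un m$ in order of decreasing length. Nica-covariance gives
\[
\psi_{\un n}(\K(X_{\un n}))\,\psi_{\un k}(\K(X_{\un k}))\subseteq\psi_{\un n\vee\un k}(\K(X_{\un n\vee\un k})).
\]
Hence the partial sums of the $\psi_{\un n}(\K(X_{\un n}))$ are closed ideals of $B_{[\un0,\un m]}$. The factors of this series are quotients of the algebras $\K(X_{\un n})$, each of which is Morita equivalent to an ideal of $A$. By Corollary \ref{C:ext}, the cores and the fixed point algebra have nuclear dimension at most $2\nd A+1$. Now apply Theorem \ref{T:fell} to the spectral subspaces of the gauge action.

Suppose that the left actions are by compacts, and let $q_{[d]}$ be the vacuum projection of \cite[Section 2]{DK23}. Then $\pi(A)q_{[d]}\subseteq\NT_X$. This projection commutes with $\pi(A)$, and $q_{[d]}t_{\un n}(X_{\un n})=\{0\}$ for $\un n\ne\un0$. So $\pi(A)q_{[d]}$ is a hereditary subalgebra of $\NT_X$. The Fock representation shows that it is isomorphic to $A$.
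\end{proof}

Theorem \ref{T:NT} applies to every relative Cuntz-Nica-Pimsner algebra of \cite{DK23}. For $d=1$, it applies to the Toeplitz-Pimsner and Cuntz-Pimsner algebras of an arbitrary separable correspondence. Thus neither the Rokhlin condition nor finite generation is needed for the conclusion of \cite{BTZ18} on finite nuclear dimension.

\begin{corollary}\label{C:class}
Suppose that $\nd A<\infty$, and let $C$ be a quotient of $\NT_X$.
\begin{enumerate}[\upshape(i)]
\item If $C$ is simple and non-elementary, or more generally has no non-zero elementary subquotient, then $C$ is $\Z$-stable and $\nd C\le1$.
\item If every ideal of $A$ satisfies the UCT and $C$ is a quotient by a gauge-invariant ideal, then $C$ satisfies the UCT.
\end{enumerate}
In particular, if every ideal of $A$ satisfies the UCT, then $\NO_X$ is classifiable whenever it is simple and non-elementary.
\end{corollary}

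\begin{proof}
By \cite[Theorem 1.1]{OAIdim}, a separable algebra of finite nuclear dimension with no non-zero elementary subquotient is $\Z$-stable and has nuclear dimension at most one. In the simple case, $\Z$-stability goes back to \cite{Win12,Tik14}. So (i) follows from Theorem \ref{T:NT}.

For (ii), consider the class of separable nuclear algebras all of whose ideals satisfy the UCT. It is closed under ideals, quotients, extensions, increasing unions and Morita equivalence. By the proofs of Theorems \ref{T:NT} and \ref{T:fell}, it contains the fixed point algebra of $C$, and then $C\rtimes\bT^d$. Crossed products by $\bZ$ preserve the UCT for nuclear algebras, so Takai duality completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH82} B. Blackadar and D. Handelman, \emph{Dimension functions and traces on C*-algebras}, J. Funct. Anal. 45 (1982).

\bibitem{BTZ18} N.P. Brown, A. Tikuisis and A.M. Zelenberg, \emph{Rokhlin dimension for C*-correspondences}, Houston J. Math. 44 (2018).

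\bibitem{DT09} M. Dadarlat and A.S. Toms, \emph{$\Z$-stability and infinite tensor powers of C*-algebras}, Adv. Math. 220 (2009).

\bibitem{DK23} J.A. Dessi and E.T.A. Kakariadis, \emph{Equivariant Nica-Pimsner quotients associated with strong compactly aligned product systems}, arXiv preprint (2023).

\bibitem{vD93} E.K. van Douwen, \emph{$\beta X$ and fixed-point free maps}, Topology Appl. 51 (1993).

\bibitem{EW24} C. Eckhardt and J. Wu, \emph{Nuclear dimension and virtually polycyclic groups}, arXiv preprint (2024).

\bibitem{ELP98} S. Eilers, T.A. Loring and G.K. Pedersen, \emph{Stability of anticommutation relations: an application of noncommutative CW complexes}, J. Reine Angew. Math. 499 (1998).

\bibitem{EFS26} S. Evington, G. Faurot and C. Schafhauser, \emph{The nuclear dimension of extensions and graph C*-algebras}, arXiv:2611.03082.

\bibitem{Gar26} E. Gardella, \emph{Equivariant $\Z$-stability for amenable actions}, arXiv:2611.00995.

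\bibitem{Haa14} U. Haagerup, \emph{Quasitraces on exact C*-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014).

\bibitem{HWZ15} I. Hirshberg, W. Winter and J. Zacharias, \emph{Rokhlin dimension and C*-dynamics}, Comm. Math. Phys. 335 (2015).

\bibitem{HW17} I. Hirshberg and J. Wu, \emph{The nuclear dimension of C*-algebras associated to homeomorphisms}, Adv. Math. 304 (2017).

\bibitem{HW23} I. Hirshberg and J. Wu, \emph{Long thin covers and nuclear dimension}, arXiv preprint (2023).

\bibitem{Kir06} E. Kirchberg, \emph{Central sequences in C*-algebras and strongly purely infinite algebras}, in: Operator Algebras, Abel Symp. 1, Springer, 2006.

\bibitem{Lin97} H. Lin, \emph{Almost commuting selfadjoint matrices and applications}, Fields Inst. Commun. 13 (1997).

\bibitem{OAIdim} OpenAI, \emph{Nuclear dimension and Jiang--Su stability without elementary subquotients}, preprint, 23 September 2026, \texttt{github.com/openai/math}.

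\bibitem{OAIch} OpenAI, \emph{The Kirchberg--R\o rdam character criterion}, preprint, 25 September 2026, \texttt{github.com/openai/math}.

\bibitem{OAIeq} OpenAI, \emph{Equivariant Jiang--Su stability for amenable actions in the unital stably finite case}, preprint, 5 October 2026, \texttt{github.com/openai/math}.

\bibitem{RT17} L. Robert and A. Tikuisis, \emph{Nuclear dimension and $\Z$-stability of non-simple C*-algebras}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem{Ror04} M. R\o rdam, \emph{The stable and the real rank of $\Z$-absorbing C*-algebras}, Internat. J. Math. 15 (2004).

\bibitem{Sza15} G. Szab\'o, \emph{The Rokhlin dimension of topological $\bZ^m$-actions}, Proc. Lond. Math. Soc. 110 (2015).

\bibitem{Tik14} A. Tikuisis, \emph{Nuclear dimension, $\Z$-stability, and algebraic simplicity for stably projectionless C*-algebras}, Math. Ann. 358 (2014).

\bibitem{TW13} A.S. Toms and W. Winter, \emph{Minimal dynamics and K-theoretic rigidity: Elliott's conjecture}, Geom. Funct. Anal. 23 (2013).

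\bibitem{Win04} W. Winter, \emph{Decomposition rank of subhomogeneous C*-algebras}, Proc. London Math. Soc. 89 (2004).

\bibitem{Win12} W. Winter, \emph{Nuclear dimension and $\Z$-stability of pure C*-algebras}, Invent. Math. 187 (2012).

\bibitem{WZ09} W. Winter and J. Zacharias, \emph{Completely positive maps of order zero}, M\"unster J. Math. 2 (2009).

\bibitem{WZ10} W. Winter and J. Zacharias, \emph{The nuclear dimension of C*-algebras}, Adv. Math. 224 (2010).

\end{thebibliography}

\end{document}
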